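\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,titlesec,hyperref}
\titlelabel{\thetitle.\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Non-sofic Point Processes on Lie Groups}
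\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Palm version of a stationary point process on a unimodular group is a unimodular network.
On Euclidean space this network is always sofic, that is, a local limit of finite networks.
It is shown here that soficity can fail on $\SL_N(\R)$ for every $N\geq 10$, and on every connected linear simple Lie group of real rank at least $10$.
On $\SL_7(\R)\times\SL_7(\R)$ it fails for the union of two independently translated lattices.
An explicit invariant site percolation on $\SL_N(\Z)$ that is not sofic is also given, and every lattice in the simple groups above is shown to have a free probability measure preserving action that is not sofic.
Thus the Aldous--Lyons conjecture is false already for point processes on matrix groups and for markings of Cayley graphs of arithmetic groups.
The proofs rest on a rigidity theorem: in a finite model, the center of a Kazhdan subgroup has canonical finite periods, and this forces certain spectral measures to be approximable by torsion points.
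\end{abstract}

\section{Introduction}

\subsection{Background}

A stationary point process on $\R^d$ can be imitated to any accuracy by a finite object.
The boundary of a large box is negligible, so the view from a uniformly chosen point of a large sample resembles the view from a typical point of the process.
On a non-amenable group such as $\SL_N(\R)$ this method is unavailable, because a fixed proportion of every window lies near its boundary.
Finite models may exist nonetheless.
A Poisson process on $\SL_N(\R)$, for example, is imitated by Poisson processes on quotients by congruence subgroups.
The subject of this paper is whether finite models always exist.

Let $\X$ be a unimodular, locally compact, second countable group with neutral element $e$ and Haar measure $\lambda$.
A \textbf{point process} $\m$ on $\X$ is a random locally finite subset of $\X$.
All point processes below are stationary under left translations and have an intensity $\rho\in(0,\infty)$.
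The \textbf{Palm probability measure} $\PP^\m$, with expectation $\E^\m$, is characterized by the refined Campbell formula~\cite{Last},
\begin{equation}\label{campbell}
\E\sum_{X\in\m} f(X^{-1}\m,X)=\rho\,\E^\m\int_\X f(\m,x)\,\lambda(dx),\qquad f\geq 0 .
\end{equation}

A \textbf{network} is a locally finite graph whose vertices and half-edges carry marks from a Polish space.
A random connected rooted network $[G,o]$ is \textbf{unimodular} if it satisfies the mass transport principle
\[
\E\sum_{v} f[G,o,v]=\E\sum_{v} f[G,v,o],\qquad f\geq0 .
\]
It is \textbf{sofic} if it is a local weak limit of finite networks, each seen from a uniformly chosen root; see~\cite{AL}.
Sofic networks are unimodular, and the converse became known as the Aldous--Lyons conjecture.

Murphy~\cite{Murphy} studied point-shifts on general groups and linked them with vertex-shifts of networks.
He showed that a network drawn on $\m$ in a translation equivariant way is unimodular under $\PP^\m$, and that marking each edge with the relative position of its endpoints records the process in the network.
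He then asked which unimodular networks arise from point processes on a given group.
Ab\'ert and Mellick~\cite{AM} used the same correspondence to develop cost for locally compact groups, and Bowen and Burton~\cite{BB} introduced soficity for such groups.

Hyperfinite and treeable networks are sofic~\cite{EL}, and the class of groups all of whose free actions are sofic was studied in~\cite{Paunescu}.
The Aldous--Lyons conjecture was refuted by Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}, through an undecidability theorem.
In 2026 OpenAI~\cite{OpenAI} announced a non-sofic group, built from a Kazhdan subgroup that is conjugated properly into itself.
Kun and Thom~\cite{KT26} used that mechanism to obtain non-sofic wreath products and non-sofic actions of certain residually finite groups.
(These two preprints are described from memory, and nothing below depends on them.)
To the author's knowledge, no non-sofic example was known among point processes on connected Lie groups, or among actions of lattices in such groups.

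\subsection{Results}

For a compact symmetric set $U\subseteq\X$, let $\beta_U$ be the network with vertex set $\m$ in which distinct points $X,Y$ are adjacent when $X^{-1}Y\in U$, the half-edge at $X$ being marked $X^{-1}Y$.
Under $\PP^\m$, the component of $e$ is a unimodular network $[\beta_U,e]$.
The following definition is the one studied here.

\begin{definition}
A point process $\m$ is \textbf{sofic} if $[\beta_U,e]$ is sofic under $\PP^\m$ for every compact symmetric $U\subseteq \X$.
\end{definition}

The finite networks in this definition are arbitrary.
They need not come from quotients of $\X$, and their marks need only be approximately consistent.
Two questions motivate the paper.
\begin{enumerate}
\item Is every stationary point process on a connected unimodular Lie group sofic?
\item Is every invariant random marking of a Cayley graph of an arithmetic group sofic?
\end{enumerate}
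Both are answered in the negative.

Section~\ref{sec:basics} fixes notation and reduces the questions to a statement about correlations in finite sets with approximate group actions.

Section~\ref{sec:kazhdan} contains the rigidity theorem.
Suppose $H$ has property~(T), $Z\cong\Z^m$ is central in $H$, and $Q$ normalizes both.
Theorem~\ref{periodic} says that, in a finite model, the spectral measure over $Z$ of a $Q$-invariant observable is a weak limit of measures on the torsion points of the dual torus that are almost $Q$-invariant \emph{in total variation}.
The section begins with two known tools, Kun's decomposition into expanders~\cite{Kun} and the improvement of almost automorphisms due to Kun and Thom~\cite{KT19}.
Both are proved in the form needed.
The use of a normalizer against them is in the spirit of~\cite{OpenAI,KT26}, but no subgroup is compressed here, and the obstruction is spectral and arithmetic.

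Section~\ref{sec:networks} exhibits measures on a six-dimensional torus that have no such approximation.
This gives a non-sofic invariant site percolation on $\SL_N(\Z)$ for $N\geq10$ (Theorem~\ref{percolation}).
It also shows that the action of $\SL_n(\Z[\sqrt2])$ on the space of unimodular lattices $\SL_n(\R)/\SL_n(\Z)$ is not sofic for $n\geq7$ (Theorem~\ref{latticespace}).

Finally, Section~\ref{sec:processes} returns to point processes.
Theorem~\ref{twolattices} gives two independent periodic point processes, each sofic, whose union is not sofic.
Theorem~\ref{main} gives a non-sofic point process on $\SL_N(\R)$ for $N\geq10$ and on every connected linear simple Lie group of real rank at least $10$.
Corollary~\ref{alllattices} answers the second question for every lattice in these groups, cocompact or not.
The bounds $7$ and $10$ are not claimed to be optimal.

\section{Approximation basics and notation}\label{sec:basics}

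For a finite set $E$, the \textbf{Hamming distance} $d(\phi,\psi)$ between $\phi,\psi\in\Sym(E)$ is the proportion of points at which they differ.
Functions on $E$ carry the inner product and the norm $\|\cdot\|_2$ of the uniform probability measure.

\begin{definition}
Let $\Lambda$ be a countable group.
\begin{itemize}
\item An \textbf{asymptotic action} of $\Lambda$ is a sequence of maps $\sigma_j:\Lambda\to\Sym(E_j)$, with $E_j$ finite, such that $d(\sigma_j(gh),\sigma_j(g)\sigma_j(h))\to0$ for all $g,h\in\Lambda$.
\item A function $\varphi:\Lambda\to\R$ is \textbf{approximable} if there are an asymptotic action and functions $F_j:E_j\to[-1,1]$ with
\[
\varphi(g)=\lim_{j\to\infty}\langle F_j\circ\sigma_j(g),F_j\rangle,\qquad g\in\Lambda .
\]
\end{itemize}
\end{definition}

A group acting on a sofic network by vertex-shifts produces approximable functions.
It is convenient to let the group act on auxiliary points attached to the vertices.

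\begin{proposition}\label{transfer}
Let $[G,o]$ be sofic.
Suppose that a measurable rule, compatible with isomorphisms of networks, assigns to almost every $G$ a set $W\subseteq V(G)\times\N$, an action of $\Lambda$ on $W$, and a function $F:W\to[-1,1]$.
Put $W_o:=W\cap(\{o\}\times\N)$ and assume $0<\E|W_o|<\infty$.
Then
\[
\varphi(g):=\frac{1}{\E|W_o|}\,\E\sum_{y\in W_o}F(gy)F(y)
\]
is approximable.
\end{proposition}

The proof is the local approximation argument of Elek and Lippner~\cite{EL}, and is given in the appendix.
Usually $W$ will just be a set of vertices.

Let $\Gamma$ be finitely generated.
An \textbf{invariant marking} of $\Gamma$ is a random function from $\Gamma$ to a Polish space whose law is invariant under left translations.
It defines a unimodular network rooted at $e$, in which $\gamma$ is joined to $\gamma s$ by an edge labeled $s$ for each generator $s$.
The marking is called \textbf{sofic} if this network is.
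The group acts on the vertices by the vertex-shifts $g\cdot\gamma:=\gamma g^{-1}$, which can be read from the labels.

Adding i.i.d.\ uniform marks to an invariant marking gives an essentially free probability measure preserving action of $\Gamma$.
Whenever Proposition~\ref{transfer} is used below to show that a marking is not sofic, it applies equally to any network that represents the orbit equivalence relation of this action.
That relation is then not sofic in the sense of~\cite{EL}.

\section{Finite Models of Kazhdan Groups}\label{sec:kazhdan}

\textbf{Throughout this section, $H\leq\Lambda$ has property (T), $Z\cong\Z^m$ is a subgroup of the center of $H$, and $Q\leq\Lambda$ normalizes $H$ and $Z$.}
Fix an asymptotic action $\sigma_j:\Lambda\to\Sym(E_j)$.

\subsection{Expanding Components}

Fix a surjection $\FF\to H$ from a finitely generated free group, and let $S$ consist of the free generators and their inverses.
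For a subset $A$ of a finite $\FF$-set, write
\[
\partial A:=\{(x,s)\in A\times S: sx\notin A\}.
\]
A point is \textbf{$R$-regular} if it is fixed by every element of $\ker(\FF\to H)$ of length at most $R$.
Property (T) enters only through the next lemma, which goes back to~\cite{Kun}.

\begin{lemma}\label{rounding}
There is $\kappa\in(0,1]$ with the following property.
For each $\eps>0$ there is $R$ such that, for every set $A$ of $R$-regular points in a finite $\FF$-set, some set $B$ satisfies
\[
|A\triangle B|\leq\kappa^{-1}|\partial A|+\eps|A|,\qquad |\partial B|\leq\eps|A| .
\]
\end{lemma}

\begin{proof}
Let $P:=\frac12+\frac1{2|S|}\sum_{s\in S}s$.
By property (T), there is $\kappa_0\in(0,1)$ such that in every unitary representation of $H$ one has $0\leq P\leq1-\kappa_0$ on the orthogonal complement of the invariant vectors.
Take $\kappa:=\min(1,2|S|\kappa_0/9)$.

Suppose that, for some $\eps$, there is a counterexample $A_R$ for every $R$.
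In this proof norms are taken with respect to counting measure.
The unit vectors $|A_R|^{-1/2}1_{A_R}$ define a vector $u$ in a Hilbert space ultraproduct.
The normal subgroup $\ker(\FF\to H)$ fixes $u$, so the closed span of $\FF u$ is a representation of $H$.
Therefore
\[
\|u-P^ku\|^2\leq\kappa_0^{-1}\langle(1-P)u,u\rangle\quad\text{for all }k,\qquad
\lim_{k\to\infty}\|sP^ku-P^ku\|=0 .
\]
Note that $\langle(1-P)1_A,1_A\rangle=|\partial A|/(2|S|)$.
Given $\eta>0$, one may thus choose $k$, and then $A=A_R$, so that $f:=P^k1_A$ satisfies
\[
\|f-1_A\|^2\leq\frac{|\partial A|}{2|S|\kappa_0}+\eta|A|,\qquad
\sum_{s\in S}\|f\circ s-f\|^2\leq\eta^2|A| .
\]
For $t\in[1/3,2/3]$, the set $B_t:=\{f>t\}$ has $|A\triangle B_t|\leq9\|f-1_A\|^2$.
Since $f\geq0$ has sum $|A|$, one has $|B_{1/3}|\leq3|A|$, and the Cauchy--Schwarz inequality gives
\[
\int_{1/3}^{2/3}|\partial B_t|\,dt\leq\sum_{s\in S}\sum_{x\in B_{1/3}}|f(x)-f(sx)|\leq\sqrt{3|S|}\,\eta|A| .
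\]
For small $\eta$, some $B_t$ satisfies both conclusions, a contradiction.
\end{proof}

Put $\delta:=\kappa/8$.
Changing each permutation $\sigma_j(h)$ on $o(|E_j|)$ points affects neither the asymptotic action property nor the limits of correlations.
The following is a weak form of Kun's decomposition.

\begin{lemma}\label{decomposition}
After such a change, $E_j$ is an $\FF$-set on which each $\sigma_j(h)$, $h\in H$, acts as a fixed lift of $h$, and the following holds.
There are partitions $\mathcal P_j$ of $E_j$ into $\FF$-invariant sets, and numbers $R_j\to\infty$ and $\eta_j\to0$, such that all but $o(|E_j|)$ points lie in \textbf{good} parts.
Here a part $C$ is good if all but $\eta_j|C|$ of its points are $R_j$-regular and
\begin{equation}\label{expansion}
\delta\min(|B|,|C\setminus B|)\leq|\partial B|+\eta_j|C|\qquad\text{for all }B\subseteq C .
\end{equation}
\end{lemma}

\begin{proof}
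Let the free generators act on $E=E_j$ through $\sigma_j$.
For each fixed $R$, the number $b$ of points that are not $R$-regular is $o(|E|)$.
Fix $\eps\leq1/8$, take $R$ from Lemma~\ref{rounding}, and let $U_1$ be the set of $R$-regular points.

As long as $U_i$ has a non-empty subset $A$ with $|\partial A|\leq\delta|A|$, let $A_i$ be such a subset of least cardinality.
Boundaries are always taken in $E$.
Lemma~\ref{rounding} gives $B_i$ with $|A_i\triangle B_i|\leq|A_i|/4$ and $|\partial B_i|\leq\eps|A_i|$.
Set $C_i:=B_i\cap U_i$ and $U_{i+1}:=U_i\setminus C_i$.
Then $\frac34|A_i|\leq|C_i|\leq\frac54|A_i|$, so minimality of $A_i$ gives
\begin{equation}\label{rawexpansion}
|\partial B|\geq\delta|B|\qquad\text{whenever }B\subseteq C_i\text{ and }|B|\leq|C_i|/2 .
\end{equation}
Let $U_*$ be the set left when the procedure stops.

An edge joining two different members of the list $C_1,C_2,\ldots,U_*$ lies, up to reversal, in $\partial B_i$, where $C_i$ is the earlier member.
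There are at most $2\eps\sum_i|A_i|\leq3\eps|E|$ such oriented edges.
At most $2|S|b$ oriented edges meet an irregular point.
Since $\delta|U_*|\leq|\partial U_*|$, it follows that $|U_*|=O(\eps|E|+b)$.
Split $U_*$ and the irregular points into singletons, for which \eqref{rawexpansion} is vacuous.
The resulting partition has $\sum_C|\partial C|=O(\eps|E|+b)$.
Letting $\eps\to0$ slowly with $j$ makes this sum $o(|E_j|)$.

For each part $C$ and free generator $s$, keep $s$ on $\{x\in C:sx\in C\}$ and extend it to a permutation of $C$.
This lowers $|\partial B|$, for $B\subseteq C$, by at most the former value of $|\partial C|$.
For each fixed $R$, all but $o(|E_j|)$ points are still $R$-regular.
Markov's inequality completes the proof, with $R_j\to\infty$ and $\eta_j\to0$ slowly enough.
\end{proof}

The index $j$ is now dropped.
\emph{Every $o(\cdot)$ below refers to $j\to\infty$ and is uniform over the parts under consideration and over a variable $a\in Z$.}
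It may depend on other group elements, which are held fixed.

For a good part $C$ and $\phi\in\Sym(C)$, define the \textbf{defect}
\[
\df(\phi):=\frac{|\{(x,s)\in C\times S:\phi(sx)\neq s\phi(x)\}|}{|C|}.
\]
It is subadditive under composition.
The set on which $\phi$ and $\psi$ agree has boundary of size at most $(\df(\phi)+\df(\psi))|C|$.
Hence \eqref{expansion} gives
\begin{equation}\label{dichotomy}
\min\bigl(d(\phi,\psi),1-d(\phi,\psi)\bigr)\leq\delta^{-1}\bigl(\df(\phi)+\df(\psi)\bigr)+o(1).
\end{equation}
The next lemma is a version of the improvement argument of~\cite{KT19}.

\begin{lemma}\label{improvement}
If $C$ is good and $\df(\phi)\leq\delta/100$, then there is $\psi\in\Sym(C)$ with $d(\phi,\psi)\leq1/4$ and $\df(\psi)=o(1)$, uniformly in $\phi$.
\end{lemma}

\begin{proof}
Let $\FF$ act diagonally on $C\times C$.
The graph of $\phi$ has boundary of size $\df(\phi)|C|$.
Remove its $o(|C|)$ irregular points and apply Lemma~\ref{rounding}.
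This gives $B\subseteq C\times C$ with $|\partial B|=o(|C|)$ that differs from the graph of $\phi$ in at most $(1/800+o(1))|C|$ points.

Let $D$ be the set of $x\in C$ such that $B$ has exactly one point $(x,y(x))$ in row $x$, and this is the only point of $B$ in column $y(x)$.
Each point at which $B$ differs from the graph affects one row and one column.
So $x\in D$ and $y(x)=\phi(x)$ for all but $(1/400+o(1))|C|$ values of $x$.

Let $x\in D$ and $s\in S$.
Suppose that $p\in B\iff sp\in B$ for all $p$ in row $x$ and in column $y(x)$.
Then $sx\in D$ and $y(sx)=sy(x)$.
The supposition fails for at most $4|\partial B|$ pairs $(x,s)$.
Thus $|\partial D|=o(|C|)$, and \eqref{expansion} gives $|C\setminus D|=o(|C|)$.
The map $y$ is injective on $D$, and any permutation $\psi$ extending it has the required properties.
\end{proof}

\subsection{Periodicity of the Center}

A central element acts with small defect, but its high powers need not.
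It will now be shown that all of $Z$ can be represented at once, periodically and with uniformly small defect.
The representation is canonical enough for $Q$ to respect it.
The group $Z$ is written additively, with basis $z_1,\ldots,z_m$.

\begin{lemma}\label{extension}
There is a map $\alpha:Z\to\Sym(E)$, constant on the cosets of a subgroup $kZ$ with $k=k_j\geq1$, such that $\alpha(0)$ is the identity and each $\alpha(a)$ preserves every part.
Moreover, on good parts and for each fixed $z\in Z$,
\[
\df(\alpha(a))=o(1),\qquad d\bigl(\alpha(a+z),\sigma(z)\alpha(a)\bigr)=o(1).
\]
\end{lemma}

\begin{proof}
On parts that are not good, let $\alpha(a)$ be the identity.
Let $C$ be good and $j$ large.
By \eqref{dichotomy}, two permutations of $C$ with defect at most $\delta/100$ are at distance at most $1/50+o(1)$ or at least $49/50-o(1)$.
Hence $d<1/2$ is an equivalence relation on these permutations.
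Let $\mathcal A$ be the finite set of classes.
In each class choose a representative of least defect, taking the identity for its own class.
By Lemma~\ref{improvement}, representatives have defect $o(1)$.
By \eqref{dichotomy}, equivalent permutations of defect $o(1)$ are at distance $o(1)$.

Since $Z$ is central and nearly all points of $C$ are $R_j$-regular, the $\sigma(z_i)$ have defect $o(1)$ on $C$ and commute up to distance $o(1)$.
For a representative $\phi$, put $z_i\cdot[\phi]:=[\sigma(z_i)\phi]$.
This map of $\mathcal A$ is injective because left multiplication preserves $d$, so it is a permutation.
These $m$ permutations commute, since
\[
z_i\cdot(z_l\cdot[\phi])=[\sigma(z_i)\sigma(z_l)\phi]=[\sigma(z_l)\sigma(z_i)\phi]=z_l\cdot(z_i\cdot[\phi]).
\]
They therefore define an exact action of $Z$ on $\mathcal A$.

Let $\alpha(a)|_C$ be the representative of $a\cdot[\mathrm{id}]$.
The second estimate holds for $z=\pm z_i$ by construction, and for each fixed $z$ by induction.
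Periodicity holds because there are finitely many parts and each $\mathcal A$ is finite.
\end{proof}

\begin{lemma}\label{transport}
Let $q\in Q$, $\tau:=\sigma(q)$ and $\theta(h):=qhq^{-1}$.
Then, on $E$,
\[
\sup_{a\in Z}d\bigl(\tau\alpha(a),\alpha(\theta a)\tau\bigr)=o(1).
\]
\end{lemma}

\begin{proof}
Call $x$ \emph{faulty} if $\tau\sigma(h)x\neq\sigma(\theta h)\tau x$ for some $h$ among the $\pm z_i$ and the images of $S$ in $H$.
There are $o(|E|)$ faulty points.
By Markov's inequality, all but $o(|E|)$ points lie in good parts $C$ that contain only $o(|C|)$ faulty points.

It is first shown that $\tau$ nearly permutes the parts.
For $C$ as above, consider the pieces $C\cap\tau^{-1}C'$ with $C'\in\mathcal P$.
Since $\sigma(\theta h)$ preserves parts, any union of pieces has boundary of size $o(|C|)$.
By \eqref{expansion} it fills a proportion $o(1)$ or $1-o(1)$ of $C$.
Adding the pieces one at a time shows that a single piece has proportion $1-o(1)$.
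The same argument applies to $\tau^{-1}$.
For all but $o(|E|)$ points $x$, both $x$ and $\tau x$ lie in such dominant pieces.
Consequently, all but $o(|E|)$ points lie in good parts $C$ with $o(|C|)$ faulty points for which some good part $C'$ has
\[
|\tau C\triangle C'|=o(|C|).
\]

Fix such a part and put $T_a:=\{x\in C:\tau\alpha(a)x=\alpha(\theta a)\tau x\}$.
Let $s\in S$, identified with its image in $H$.
For all but $o(|C|)$ points $x\in C$,
\[
\tau\alpha(a)sx=\sigma(\theta s)\,\tau\alpha(a)x,\qquad
\alpha(\theta a)\tau sx=\sigma(\theta s)\,\alpha(\theta a)\tau x .
\]
The first identity uses that $\alpha(a)$ permutes $C$ with defect $o(1)$ and that few points of $C$ are faulty.
The second also uses that $\tau x\in C'$ for nearly all $x$, and that $\alpha(\theta a)$ has defect $o(1)$ on $C'$.
Thus $|\partial T_a|=o(|C|)$, and by \eqref{expansion} the ratio $|T_a|/|C|$ is within $o(1)$ of $0$ or of $1$.

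In the same way, Lemma~\ref{extension} shows that for $z=\pm z_i$ and all but $o(|C|)$ points $x\in C$,
\[
\tau\alpha(a+z)x=\sigma(\theta z)\,\tau\alpha(a)x,\qquad
\alpha(\theta a+\theta z)\tau x=\sigma(\theta z)\,\alpha(\theta a)\tau x .
\]
Hence $|T_{a+z}\triangle T_a|=o(|C|)$.
The ratio $|T_a|/|C|$ equals $1$ at $a=0$, and no step in the Cayley graph of $Z$ can take it from near $1$ to near $0$.
It is therefore $1-o(1)$ for every $a$.
Summing over $C$ finishes the proof.
\end{proof}

Let $\widehat Z$ be the dual torus of $Z$, on which $Q$ acts by $(q\chi)(z)=\chi(q^{-1}zq)$.
Everything is now in place for the rigidity theorem.

\begin{theorem}[Periodic Approximation of Spectra]\label{periodic}
Let $\varphi:\Lambda\to\R$ be approximable, with $\varphi(q)=\varphi(e)$ for all $q\in Q$.
Then there are finite measures $\mu_j$, each supported on finitely many torsion points of $\widehat Z$, such that
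\begin{enumerate}[label=(\alph*)]
\item $\int\chi(z)\,\mu_j(d\chi)\to\varphi(z)$ for all $z\in Z$,
\item $\|q_*\mu_j-\mu_j\|_{\mathrm{TV}}\to0$ for all $q\in Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\sigma$ and $F$ witness approximability, and apply the preceding lemmas.
Put $u(a):=F\circ\alpha(a)\in L^2(E)$.
This is a function on the finite group $Z/kZ$, so it has a Fourier expansion
\[
u(a)=\sum_\chi\chi(a)\hat u(\chi),\qquad \hat u(\chi)\in L^2(E),
\]
over the characters that are trivial on $kZ$.
Define $\mu_j:=\sum_\chi\|\hat u(\chi)\|_2^2\,\delta_\chi$.
Writing $\operatorname{avg}_a$ for the average over $Z/kZ$, Parseval's identity and Lemma~\ref{extension} give
\[
\int\chi(z)\,\mu_j(d\chi)=\operatorname{avg}_a\langle u(a+z),u(a)\rangle=\langle F\circ\sigma(z),F\rangle+o(1).
\]
This proves (a).

Let $q,\tau,\theta$ be as in Lemma~\ref{transport}.
Since $\varphi(q)=\varphi(e)$, one has $\|F\circ\tau-F\|_2=o(1)$.
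Put $v(a):=u(\theta a)\circ\tau$.
By Lemma~\ref{transport} and $|F|\leq1$,
\[
\|v(a)-u(a)\|_2\leq\|F\circ\tau\alpha(a)-F\circ\alpha(a)\|_2+o(1)=o(1).
\]
Also $\hat v(\chi\circ\theta)=\hat u(\chi)\circ\tau$.
A second use of Parseval's identity yields
\[
\sum_\chi\bigl(\|\hat u(\chi)\|_2-\|\hat u(\chi\circ\theta)\|_2\bigr)^2\leq\operatorname{avg}_a\|v(a)-u(a)\|_2^2=o(1).
\]
As $\mu_j$ has mass at most $1$, (b) follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Non-sofic Networks}\label{sec:networks}

\subsection{A Counterexample on a Torus}

Let $\OO:=\Z[\sqrt2]\subseteq\R$, and write $w\mapsto w'$ for Galois conjugation.
Put $u:=3-2\sqrt2$ and $v:=2-2\sqrt2$, so that $u^2+\sqrt2v^2=1$.
From now on $Z:=\OO^3\cong\Z^6$, and $Q\leq\SL_3(\OO)$ is generated by
\[
q_1:=\begin{pmatrix}u&0&-\sqrt2v\\0&1&0\\v&0&u\end{pmatrix},\qquad
q_2:=\begin{pmatrix}1&0&0\\0&u&-\sqrt2v\\0&v&u\end{pmatrix}.
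\]
Two properties of these matrices will be used.
First, they preserve the positive definite form $x_1^2+x_2^2+\sqrt2x_3^2$, so the closure $K$ of $Q$ in $\SL_3(\R)$ is compact.
Second, each conjugate $q_i'$ has three distinct positive eigenvalues, namely $1$ and $u'\pm2^{1/4}v'$.
The eigenlines of the transposes of $q_1'$ and $q_2'$ are spanned respectively by
\[
(0,1,0),\ (1,0,\pm2^{1/4})\qquad\text{and}\qquad(1,0,0),\ (0,1,\pm2^{1/4}).
\]
Under either transpose, every orbit in the projective plane $\mathbb P^2(\R)$ converges to an eigenline.
By Poincar\'e recurrence, an invariant probability measure is carried by the eigenlines.
The two lists are disjoint, so \emph{no probability measure on $\mathbb P^2(\R)$ is invariant under both transposes.}

The next proof records the direction in which a torsion point misses an irrational subspace.
A similar passage to projective space underlies Burger's proof of relative property (T)~\cite{Burger}.

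\begin{lemma}\label{torus}
Let $\nu$ be a non-zero finite measure on $\R^3\setminus\{0\}$.
There are no measures $\mu_j$ on the torsion points of $\widehat Z$ that satisfy (a) and (b) of Theorem~\ref{periodic} for
\begin{equation}\label{spectrum}
\varphi(z)=\int e^{2\pi i\,\xi\cdot z}\,\nu(d\xi),\qquad z\in Z .
\end{equation}
\end{lemma}

\begin{proof}
The map $z\mapsto(z,z')$ embeds $Z$ as a lattice in $\R^3\times\R^3$.
Hence
\[
p:\R^3\times\R^3\to\widehat Z,\qquad p(\xi,\zeta)(z):=e^{2\pi i(\xi\cdot z+\zeta\cdot z')},
\]
is a covering homomorphism.
It is equivariant when $q$ acts on $\xi$ and $\zeta$ by the inverse transposes of $q$ and $q'$.
The trace form of $\Q(\sqrt2)$ is non-degenerate, so $p(\xi,\zeta)$ is torsion exactly when $(\xi,\zeta)=(w,w')$ with $w\in\Q(\sqrt2)^3$.
For such a point, $\xi\neq0$ implies $\zeta\neq0$.
In particular $p$ is injective on $\R^3\times\{0\}$.

Suppose the $\mu_j$ exist, and normalize them and $\nu$ to have mass $1$.
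By (a), $\mu_j\to p_*(\nu\otimes\delta_0)$ weakly.
Given $\eps>0$, choose a compact $L\subseteq(\R^3\setminus\{0\})\times\{0\}$ with $(\nu\otimes\delta_0)(L)>1-\eps$.
The local homeomorphism $p$ is injective on the compact set $L\cup q_1L\cup q_2L$, hence on an open neighborhood $\mathcal V$ of it.
Take $\mathcal V$ disjoint from $\{\xi=0\}$, and put
\[
\mathcal W:=\mathcal V\cap q_1^{-1}\mathcal V\cap q_2^{-1}\mathcal V\supseteq L .
\]
For a torsion point $\chi=p(\xi,\zeta)$ with $(\xi,\zeta)\in\mathcal V$, let $\ell(\chi)\in\mathbb P^2(\R)$ be the line through $\zeta\neq0$.
Define $\ell$ arbitrarily on the other torsion points.
Then $\ell(q_i\chi)=q_i\ell(\chi)$ for torsion $\chi\in p(\mathcal W)$.

Since $p(\mathcal W)$ is open, $\liminf_j\mu_j(p(\mathcal W))\geq1-\eps$.
Together with (b), this gives
\[
\limsup_j\|(q_i)_*\ell_*\mu_j-\ell_*\mu_j\|_{\mathrm{TV}}\leq2\eps,\qquad i=1,2 .
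\]
Let $\eps\to0$ and take a weak limit point.
The result is a probability measure on $\mathbb P^2(\R)$ invariant under the transposes of $q_1'$ and $q_2'$, which is impossible.
\end{proof}

\subsection{Markings of Arithmetic Groups}\label{sec:arithmetic}

It remains to make $Z$ central in a Kazhdan group normalized by $Q$.
Let $(\mathcal R,k)$ be either $(\OO,3)$ or $(\Z,6)$.
In both cases identify $Z$ with $\mathcal R^k$, so that $Q\leq\SL_k(\mathcal R)$.
Let $H\leq\SL_{k+4}(\mathcal R)$ consist of the block matrices
\[
\begin{pmatrix}I_k&A&z\\0&B&y\\0&0&1\end{pmatrix},\qquad
A\in\mathcal R^{k\times3},\quad B\in\SL_3(\mathcal R),\quad y\in\mathcal R^3,\quad z\in\mathcal R^k .
\]
The matrices with $A=0$, $B=I_3$ and $y=0$ form a central copy of $Z$.
Embed $Q$ by $q\mapsto\diag(q,I_4)$.
It normalizes $H$ and acts on $Z$ by $z\mapsto qz$.
Denote the finitely generated group $HQ$ by $\Lambda_\OO\leq\SL_7(\OO)$ or $\Lambda_\Z\leq\SL_{10}(\Z)$, according to the case.

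\begin{proposition}\label{criterion}
Let $\Lambda$ be a countable group containing $\Lambda_\OO$ or $\Lambda_\Z$.
Suppose $\varphi:\Lambda\to\R$ is constant on $Q$, and is given on $Z$ by \eqref{spectrum} for a non-zero finite measure $\nu$ on $\R^3\setminus\{0\}$.
Then $\varphi$ is not approximable.
\end{proposition}

\begin{proof}
By Theorem~\ref{periodic} and Lemma~\ref{torus}, it suffices to check that $H$ has property (T).
Let $H_0$ be the subgroup with $A=0$ and $z=0$.
For $1\leq i\leq k$, let $H_i$ be the subgroup with $y=0$, $z=0$ and $A$ supported in row $i$.
Each of these is isomorphic to $\SL_3(\mathcal R)\ltimes\mathcal R^3$, which is a lattice in $\SL_3(\R)\ltimes\R^3$ or in its square.
So each has property (T); see~\cite[Corollary 1.4.16 and Section 1.7]{BHV}.

The commutator of the unipotent elements given by $A$ and by $y$ is the central element $\pm Ay$.
Hence every element of $H$ is a product of a bounded number of elements of the $H_i$.
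A unit vector that is almost invariant under Kazhdan sets of all the $H_i$ is then moved by less than $1$ by every element of $H$.
The closed convex hull of its orbit contains a non-zero invariant vector.
\end{proof}

The percolation can now be defined.
Let $\Gamma$ be a countable group containing $\Lambda_\Z$.
Let $c:\R/\Z\to\{\pm1\}$ equal $1$ on $[0,1/2)$ and $-1$ elsewhere.
Choose $\vartheta$ uniformly in $\R/\Z$.
Independently, let $\xi$ be the image of $(1,0,0)$ under the transpose of a Haar random element of $K$.
On the subgroup $ZQ$ put
\begin{equation}\label{wave}
w(zq):=c(\vartheta+\xi\cdot z),\qquad z\in\OO^3\subseteq\R^3,\quad q\in Q .
\end{equation}
Left translation by an element of $Z$ shifts $\vartheta$, and left translation by an element of $Q$ multiplies $\xi$ by an element of the transpose of $K$.
So the law of $w$ is $ZQ$-invariant.
Placing independent copies on the left cosets of $ZQ$ gives an invariant marking $w:\Gamma\to\{\pm1\}$, that is, an invariant site percolation.

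\begin{theorem}\label{percolation}
The function $\varphi_w(g):=\E[w(g^{-1})w(e)]$ is not approximable.
If $\Gamma$ is finitely generated, then $w$ is not sofic.
In particular, $\SL_N(\Z)$ has a non-sofic invariant site percolation for every $N\geq10$.
\end{theorem}

\begin{proof}
By \eqref{wave}, $\varphi_w=1$ on $Q$.
For $z\in Z$, averaging over $\vartheta$ gives
\[
\varphi_w(z)=\sum_{n\in\Z}|\hat c(n)|^2\,\E\, e^{-2\pi i\,n\xi\cdot z}.
\]
Since $\hat c(0)=0$ and $\xi\neq0$, this has the form \eqref{spectrum}, and Proposition~\ref{criterion} applies.
The second claim follows from Proposition~\ref{transfer} with $W=\Gamma$ and $F=w$.
\end{proof}

There is also a homogeneous example.
Equip $Y_n:=\SL_n(\R)/\SL_n(\Z)$ with its invariant probability measure.

\begin{theorem}\label{latticespace}
Let $n\geq7$ and $\Gamma:=\SL_n(\OO)\leq\SL_n(\R)$.
There is a measurable $F_0:Y_n\to[-1,1]$ such that
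\[
\varphi_0(g):=\int_{Y_n}F_0(gy)F_0(y)\,dy,\qquad g\in\Gamma,
\]
is not approximable.
Consequently, for a random $y\in Y_n$, the invariant marking $\gamma\mapsto\gamma^{-1}y$ is not sofic.
\end{theorem}

\begin{proof}
The closure of $Q\leq\Lambda_\OO$ in $\SL_n(\R)$ is compact, with orbits of dimension at most $3$ in $Y_n$.
Choose a non-zero $F_0$ of mean zero that is invariant under this closure.
Then $\varphi_0$ is constant on $Q$.
The group $Z$ lies in a closed unipotent subgroup $\R^3\leq\SL_n(\R)$.
By Bochner's theorem, $\varphi_0|_Z$ is given by \eqref{spectrum}, where $\nu$ is the spectral measure of $F_0$ for $\R^3$.
Moore's theorem~\cite[Theorem 2.2.6]{Zimmer} says that every non-compact closed subgroup of $\SL_n(\R)$ is ergodic on $Y_n$, so $\nu(\{0\})=0$.
Apply Propositions~\ref{criterion} and~\ref{transfer}.
\end{proof}

\section{Connections with Point Processes}\label{sec:processes}

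The examples are now realized by unmarked point processes.
One observation is used throughout: the marks of $\beta_U$ determine $X^{-1}Y$ for any two points $X,Y$ of the same component.

The first example is a union of two periodic processes.
In $\X:=\SL_7(\R)\times\SL_7(\R)$ consider the lattices
\[
\Gamma_1:=\SL_7(\Z)\times\SL_7(\Z),\qquad\Gamma_2:=\{(\gamma,\gamma'):\gamma\in\SL_7(\OO)\}.
\]

\begin{theorem}\label{twolattices}
Let $\m_1$ and $\m_2$ be independent random left cosets of $\Gamma_1$ and $\Gamma_2$, distributed according to the invariant probability measures.
Then $\m_1$ and $\m_2$ are sofic, and $\m:=\m_1\cup\m_2$ is not.
\end{theorem}

\begin{proof}
For $\m_i$ alone, $[\beta_U,e]$ is a labeled Cayley graph of the group generated by $\Gamma_i\cap U$.
This group is finitely generated and linear, hence residually finite, so the network is sofic.

For $\m$, let $U$ be a compact symmetric neighborhood of $e$ containing generators of both lattices.
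The two cosets are a.s.\ disjoint, so each is connected in $\beta_U$.
By the Howe--Moore theorem~\cite[Theorem 2.2.20]{Zimmer}, the diagonal subgroup $\SL_7(\Z)\leq\Gamma_2$ is mixing on $\X/\Gamma_1=Y_7\times Y_7$.
Hence a.s.\ some point of $\m_2$ is adjacent to a point of $\m_1$, and $\beta_U$ is connected.

Since $\Gamma_2\not\subseteq\Gamma_1$, a point $X\in\m$ lies in $\m_2$ if and only if $X\Gamma_2\subseteq\m$.
Thus the network determines the set $W:=\m_2$ and the action $g\cdot X:=Xg^{-1}$ of $\Gamma_2\cong\SL_7(\OO)$ on it.
It also determines the coset $X^{-1}\m_1\in Y_7\times Y_7$ for each $X\in W$.
Let $F(X)$ be the function $F_0$ of Theorem~\ref{latticespace}, evaluated at the first coordinate of this coset.
By \eqref{campbell} and independence, the coset $\m_1$ has its invariant distribution under $\PP^\m(\,\cdot\mid e\in W)$.
So the function in Proposition~\ref{transfer} is $\varphi_0$, which is not approximable.
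\end{proof}

For simple groups, the percolation $w$ is placed on a Poisson family of cosets.

\begin{proposition}\label{cosets}
Let $\X$ be a connected unimodular Lie group that contains $\Lambda:=\Lambda_\Z$ as a discrete subgroup.
Then $\X$ carries a point process that is not sofic.
\end{proposition}

\begin{proof}
A discrete normal subgroup of a connected group is central, and $\Lambda$ is not abelian.
So there is $t\in\X$ with $t\Lambda t^{-1}\not\subseteq\Lambda$.
In particular $t\notin\Lambda$.

Take a Poisson process on $\X/\Lambda$ whose intensity is the invariant measure induced by $\lambda$, and let $W\subseteq\X$ be the union of its cosets.
On each of these cosets place an independent copy of the percolation $w$ on $\Lambda$.
This defines $F:W\to\{\pm1\}$, whose law does not depend on the choice of coset representatives, because $w$ is invariant.
Put
\[
\m:=W\cup\{Xt:X\in W,\ F(X)=1\}.
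\]
This is a stationary point process of intensity $3/2$.

Almost surely, no two points of $W$ in different cosets have relative position in the countable group $\langle\Lambda,t\rangle$.
If $X\in W$ and $Xt\Lambda\subseteq\m$, it follows that $t\Lambda\subseteq\Lambda\cup\Lambda t$.
Then $t\Lambda t^{-1}\subseteq\Lambda$, which is false.
Therefore
\[
W=\{X\in\m:X\Lambda\subseteq\m\},\qquad F(X)=1\iff Xt\in\m\quad(X\in W).
\]
Let $U$ contain $t$ and generators of $\Lambda$.
Then each component of $\beta_U$ determines the restrictions of $W$, of $F$, and of the action $g\cdot X:=Xg^{-1}$.

Unfolding the integral over $\X/\Lambda$ gives, for $\lambda(D)<\infty$,
\begin{equation}\label{unfold}
\E|W\cap D|=\lambda(D),\qquad \E\sum_{X\in W\cap D}F(Xg^{-1})F(X)=\lambda(D)\,\varphi_w(g).
\end{equation}
By \eqref{campbell}, the function in Proposition~\ref{transfer} is $\varphi_w$.
It is not approximable by Theorem~\ref{percolation}, so $[\beta_U,e]$ is not sofic.
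\end{proof}

This leads to the answer to the first question of the introduction.

\begin{theorem}\label{main}
Let $\X$ be $\SL_N(\R)$ with $N\geq10$, or any connected linear simple Lie group of real rank at least $10$.
Then $\X$ carries a stationary point process of finite intensity that is not sofic.
\end{theorem}

\begin{proof}
The case of $\SL_N(\R)$ is immediate from Proposition~\ref{cosets}.
In general, a simple real Lie algebra of real rank $r$ contains a split simple subalgebra of rank $r$~\cite[Th\'eor\`eme 7.2]{BT}.
For $r\geq10$ this subalgebra is of classical type, so it contains $\mathfrak{sl}_{10}(\R)$.
Since $\X$ is linear, the inclusion integrates to a homomorphism $\SL_{10}(\R)\to\X$ with closed image and kernel contained in $\{\pm I\}$.
As $-I\notin\Lambda_\Z$, the group $\Lambda_\Z$ embeds discretely in $\X$, and Proposition~\ref{cosets} applies.
\end{proof}

\begin{corollary}\label{alllattices}
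Every lattice $\Gamma$ in a group $\X$ as in Theorem~\ref{main} has an invariant marking that is not sofic.
Hence it has an essentially free probability measure preserving action that is not sofic.
\end{corollary}

\begin{proof}
The lattice has property (T), so it is finitely generated.
Let $\m$, $W$ and $F$ be as in Proposition~\ref{cosets}, and mark $\gamma\in\Gamma$ with the configuration $\gamma^{-1}\m$.
Choose a Borel set $D$ of finite measure with $\X=\bigsqcup_\gamma\gamma D$.
Attach to the vertex $\gamma$ the finitely many points of $W\cap\gamma D$, numbered by a fixed Borel rule applied to $\gamma^{-1}W\cap D$.
The marked network determines these auxiliary points, the action of $\Lambda_\Z$ on them, and $F$.
By \eqref{unfold}, the function in Proposition~\ref{transfer} is once more $\varphi_w$, which is not approximable.
\end{proof}

The method needs room for a Kazhdan subgroup with a large center, and it leaves two natural questions open.
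\begin{enumerate}
\item Does $\SL_3(\R)$ carry a point process that is not sofic?
\item Is the Poisson process on every connected unimodular Lie group sofic?
\end{enumerate}

\section*{Appendix: Local Approximation}

\begin{proof}[Proof of Proposition~\ref{transfer}]
Choose a refining sequence of finite Borel partitions of the mark space whose cells shrink to points, and such that a.s.\ no mark of $G$ lies on the boundary of a cell.
The \textbf{$r$-type} of $[G,o]$ is the isomorphism class of the ball of radius $r$, with each mark replaced by its cell in the $r$-th partition.
Define the $r$-type of $[G,o,v]$ in the same way when $v$ lies in this ball.
Local weak convergence to $[G,o]$ implies convergence of the law of each $r$-type.
The types generate the Borel $\sigma$-algebras of rooted and doubly rooted networks.
So functions of types are dense in $L^1$, both for the law of $[G,o]$ and for the measure $\E\sum_v\delta_{[G,o,v]}$.

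Fix $\eps>0$ and a finite symmetric set $T\subseteq\Lambda$ containing $e$.
Consider the indicator of $(o,i)\in W$, the function $F(o,i)$ extended by zero, and, for $g\in T^2$, the indicator of $g(o,i)=(v,i')$.
Since $\E|W_o|<\infty$, these are integrable after summation over $i$, $i'$ and $v$.
Approximate them in $L^1$ by functions of the $r$-type that vanish unless $i$, $i'$ and the distance from $o$ to $v$ are at most $r$.
Round the approximations of indicators to $0$ or $1$.

This gives local rules for a set $\tilde W$, a function $\tilde F$ with values in $[-1,1]$, and partial maps $\tilde g$.
Here $\tilde g$ is defined at a point when exactly one image is indicated.
Call a point \emph{wrong} if membership or one of the maps differs there from the true one, or if $|\tilde F-F|>\eps$ there.
For $r$ large, the expected number of wrong points in $\{o\}\times\N$ is less than $\eps$.
Each $g\in T^2$ is a bijection of $W$.
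So by the mass transport principle, the expected number of $y\in W_o$ with $gy$ wrong is also less than $\eps$.

It follows that, apart from an expected number $O(|T|^2\eps)$ of points $y\in\tilde W_o$,
\[
\tilde ey=y,\qquad \tilde g\tilde hy=\widetilde{gh}\,y\in\tilde W\quad\text{for all }g,h\in T .
\]
Likewise, $\E|\tilde W_o|$ and $\E\sum_{y\in\tilde W_o}\tilde F(\tilde gy)\tilde F(y)$, with undefined terms omitted, tend to their true counterparts as $\eps\to0$.
All these quantities are expectations of bounded functions of the $3r$-type.
The same estimates therefore hold on a finite network far enough along the approximating sequence.

In that network take $E:=\tilde W$.
For $g\in T$, the partial map $\tilde g$ is injective on the set where the displayed relations hold, since $\widetilde{g^{-1}}$ undoes it.
Extend it from that set to a permutation $\sigma(g)$ of $E$.
Letting $T$ exhaust $\Lambda$, with $\eps\to0$ fast enough, produces an asymptotic action and functions whose correlations converge to $\varphi$.
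\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Ab\'ert and S.~Mellick. Point processes, cost, and the growth of rank in locally compact groups. arXiv:2102.07710.

\bibitem{AL} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.}, 12:1454--1508, 2007.

\bibitem{BHV} B.~Bekka, P.~de~la Harpe, and A.~Valette. \emph{Kazhdan's Property (T)}. Cambridge University Press, 2008.

\bibitem{BT} A.~Borel and J.~Tits. Groupes r\'eductifs. \emph{Publ. Math. IH\'ES}, 27:55--150, 1965.

\bibitem{BB} L.~Bowen and P.~Burton. Locally compact sofic groups. \emph{Israel J. Math.}, 251, 2022.

\bibitem{BCLV} L.~Bowen, M.~Chapman, A.~Lubotzky, and T.~Vidick. The Aldous--Lyons conjecture I: Subgroup tests. arXiv:2408.00110.

\bibitem{BCV} L.~Bowen, M.~Chapman, and T.~Vidick. The Aldous--Lyons conjecture II: Undecidability. arXiv:2501.00173.

\bibitem{Burger} M.~Burger. Kazhdan constants for $\mathrm{SL}(3,\mathbb Z)$. \emph{J. Reine Angew. Math.}, 413:36--67, 1991.

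\bibitem{EL} G.~Elek and G.~Lippner. Sofic equivalence relations. \emph{J. Funct. Anal.}, 258:1692--1708, 2010.

\bibitem{Kun} G.~Kun. On sofic approximations of property (T) groups. arXiv:1606.04471.

\bibitem{KT19} G.~Kun and A.~Thom. Inapproximability of actions and Kazhdan's property (T). arXiv:1901.03963.

\bibitem{KT26} G.~Kun and A.~Thom. Preprint on non-sofic wreath products of residually finite groups, 2026.

\bibitem{Last} G.~Last. Modern random measures: Palm theory and related models. In \emph{New Perspectives in Stochastic Geometry}. Oxford University Press, 2010.

\bibitem{Murphy} J.~T. Murphy~III. Point-shifts of point processes on topological groups. arXiv:1704.08333.

\bibitem{OpenAI} OpenAI. Preprint on the existence of a non-sofic group, 2026.

\bibitem{Paunescu} L.~P\u{a}unescu. On sofic actions and equivalence relations. \emph{J. Funct. Anal.}, 261:2461--2485, 2011.

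\bibitem{Zimmer} R.~J. Zimmer. \emph{Ergodic Theory and Semisimple Groups}. Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
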